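\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\title{Conformal weldings of random surfaces:\\ a sharp threshold for quasisymmetric gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sheffield showed that two independent Liouville quantum gravity surfaces with the same parameter can be conformally welded by matching quantum boundary length. We determine how far the gluing may depart from this rule. Take surfaces with parameters $\gamma_1,\gamma_2\in[0,2)$, coupled in any way. Almost surely, every gluing that is $K$-quasisymmetric in quantum length with $K<4/(\gamma_1\gamma_2)$ has a unique conformal welding, and its conformal maps are H\"older continuous. For every $K>4/(\gamma_1\gamma_2)$, almost surely some such gluing has no conformal welding.
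\end{abstract}

\section{Introduction}

\subsection{Overview}

Sheffield's quantum zipper theorem \cite{She} concerns two independent Liouville quantum gravity surfaces with the same parameter $\gamma\in(0,2)$. If they are glued according to quantum boundary length, then the result has exactly one conformal structure, and the seam is an SLE$_\kappa$ with $\kappa=\gamma^2$.

Classical welding theory has a stability property that is absent from this statement. Two Euclidean discs can be welded by arc length, but also by every quasisymmetric homeomorphism. Our goal is to find out how much of this stability survives for quantum surfaces. We will see that there is a phase transition. In the setting of SLE$_\kappa$, quantum length may be distorted with any exponent $K<4/\kappa$, even by someone who has looked at both surfaces, and the constant $4/\kappa$ is sharp. Independence and equality of the parameters play no role.

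Earlier work follows two lines. The first extends Sheffield's exact coupling to other surfaces \cite{DMS,AHS}, to fields on the circle \cite{BJ,FS}, and to $\gamma=2$ \cite{HP,KMSc}. It identifies the law of the seam, and it requires an exact match of lengths. The second line is analytic. Astala, Jones, Kupiainen and Saksman \cite{AJKS} welded a subcritical quantum surface to a Euclidean disc. Kupiainen, McAuley and Saksman \cite{KMS} and Binder and Kojar \cite{BK} welded two independent quantum surfaces by length when both parameters are small. The result of \cite{KMS} holds for all relative rotations at once, and it is the closest published work to ours.

We follow \cite{AJKS} in using the white noise representation of \cite{BM}, in deriving H\"older continuity from modulus estimates, and in deriving uniqueness from \cite{JS}. Our modulus estimates are obtained differently. They rest on a sharp inequality for the bottlenecks of a \emph{single} surface. Once that is proved, the gluing argument is deterministic.

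\subsection{Quantum length and gluing maps}

Identify $\T=\mathbb R/\mathbb Z$ with the unit circle, and let $\D^*$ be the exterior of $\overline\D$ in the sphere. For a free boundary Gaussian free field (GFF) $h$ on $\D$ and $\gamma\in[0,2)$, the quantum boundary length measure \cite{DS} is
$$\nu_h=\lim_{\eps\to0}\eps^{\gamma^2/4}e^{\gamma h_\eps(x)/2}dx.$$
Let $h_1,h_2$ be two such fields with an \emph{arbitrary} joint law. Let $\nu_1,\nu_2$ be their boundary measures, with parameters $\gamma_1,\gamma_2\in[0,2)$, normalized to have mass one.

A {\bf gluing} is an orientation-preserving homeomorphism $\phi$ of $\T$. A {\bf conformal welding} of $\phi$ is a pair of conformal maps $f,g$ from $\D,\D^*$ onto the two sides of a Jordan curve, with $f=g\circ\phi$ on $\T$. We call $\phi$ {\bf $K$-quasisymmetric in quantum length} if for some $C$ and all arcs $J\subset I\subset\T$,
\begin{equation}\label{qs}
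C^{-1}\Bigl(\frac{\nu_1(J)}{\nu_1(I)}\Bigr)^{K}\le\frac{\nu_2(\phi J)}{\nu_2(\phi I)}\le C\Bigl(\frac{\nu_1(J)}{\nu_1(I)}\Bigr)^{1/K}.
\end{equation}
Write $F_a(x)=\nu_a[0,x]$ and $\psi=F_2\circ\phi\circ F_1^{-1}$. Length-preserving gluings are those for which $\psi$ is a rotation, and $K=1$ means that $\psi$ is bi-Lipschitz. If $\psi$ extends to a $K$-quasiconformal self-map of $\D$, then \eqref{qs} holds \cite[Section 3.10]{AIM}.

\subsection{Theorem statements}

Set $K_c=4/(\gamma_1\gamma_2)\in(1,\infty]$.

\begin{theorem}\label{below}
Almost surely, every gluing that is $K$-quasisymmetric in quantum length for some $K<K_c$ has a conformal welding $(f,g)$. It is unique up to post-composition with a M\"obius map. Both maps are H\"older continuous up to $\T$, and the curve is conformally removable.
\end{theorem}

\begin{theorem}\label{above}
Almost surely, for every $K>K_c$ there is a $K$-quasiconformal self-map of $\D$, with boundary values $\psi$, such that $F_2^{-1}\circ\psi\circ F_1$ has no conformal welding.
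\end{theorem}

The null set in Theorem \ref{below} does not depend on the gluing. The theorem is local, so it also applies to the surfaces of \cite[Theorem 1.8]{She}.

\begin{corollary}\label{wedges}
For $a=1,2$, let $\mathcal S_a$ be a $\gamma_a$-quantum wedge in Liouville quantum gravity with parameter $\gamma_a\in(0,2)$. In any coupling, the following holds almost surely. Glue an open boundary arc of $\mathcal S_1$ to one of $\mathcal S_2$, compatibly with orientation, by any homeomorphism that locally satisfies \eqref{qs} with $K<K_c$. Then the conformal structures of the two interiors extend uniquely across the seam.
\end{corollary}

These results strengthen the existence and uniqueness assertions of \cite{She}. They do not identify the law of the seam in new cases. We also do not treat $K=K_c$ or $\gamma_a=2$.

\subsection{Organization}

Section \ref{s.geo} explains the value of $K_c$. Section \ref{s.gff} contains the free field estimates, and Section \ref{s.necks} draws their consequences for one surface. Section \ref{s.below} proves Theorem \ref{below} and Corollary \ref{wedges}. Section \ref{s.above} proves Theorem \ref{above}, and Section \ref{s.q} lists some questions. In almost sure estimates, the constants $c,C>0$ may depend on the sample and on $\phi$.

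\section{Geometric interpretation}\label{s.geo}

This section is heuristic and is not used in the proofs.

The quantum length of an arc exceeds its typical value by a factor $e^d$ with probability about $e^{-pd}$, where $p=4/\gamma^2$. Such an arc bounds a bulb behind a narrow neck. Its endpoints are far apart along the boundary, but they are conformally adjacent over a range of $d$ logarithmic length scales. Call $d$ the depth of the neck. Searching $s$ scales below any given arc offers $e^s$ trials, and so finds a neck of depth about $s/p$.

Now take a neck of depth $d$ in the first surface. The gluing can stretch the $d$ scales at one of its endpoints to $Kd$ scales, and so attach it to a neck of depth $Kd/p_2$ in the second surface. This neck can in turn be attached to one of depth $K^2d/(p_1p_2)$ in the first. If $K^2>p_1p_2=K_c^2$, the depths grow. The necks then form a widening corridor that reaches a single point within finite extremal distance, which is impossible in the plane. This is the same kind of obstruction as in Oikawa's classical examples \cite{Oik}.

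If $K^2<p_1p_2$, such chains die out. The work lies in showing that no more complicated arrangement of necks does better.

\section{Gaussian free field estimates}\label{s.gff}

\subsection{Tame measures}

We write $|I|$ and $|x-x'|$ for Euclidean length and distance on $\T$, and $3I$ for the concentric triple of $I$. A \emph{grid} is a rotated copy of the binary tree of half-open dyadic arcs. The word \emph{dyadic} refers to the unrotated grid. A \emph{subtree} is a finite nonempty set of arcs of one grid that is closed under taking parents. An arc $J$ is \emph{$A$-close} to $I$ if their centers are within $A|I|$ and $A^{-1}\le|J|/|I|\le A$.

A \emph{gauge} is a continuous function $w:\T\times(0,1]\to(0,\infty)$. We write $w(I)=w(x,y)$ if $I$ has center $x$ and length $y$, and $w^*(x,y)=\sup_{y'\le y}w(x,y')$. Given a measure $\nu$, set
$$\xi(I)=\sup_{J,J'\ 4\text{-close to }I}\log\frac{w(J)}{w(J')\wedge\nu(J')},\qquad
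\chi(I)^2=\frac1{|I|}\int_I\log^2\frac{w^*(x,|I|)}{w(x,|I|)}\,dx.$$

A \emph{separated family} consists of an even number $m\ge2$ of dyadic arcs $J_1,\dots,J_m$, in counterclockwise order, whose triples are disjoint. Indices are taken modulo $m$. We always write $x_i$ and $y_i$ for the center and length of $J_i$, and $\ell_i$ for the length of the counterclockwise arc $[x_i,x_{i+1}]$. We also write
$$L=\sum_i\log(\ell_i/y_i)=\sum_i\log(\ell_i/y_{i+1}).$$
Since $\ell_i\ge3\sqrt{y_iy_{i+1}}$, we have $L\ge m$.

For $q>1$, a probability measure $\nu$ on $\T$ is {\bf $q$-tame} if it has a gauge with the following properties.
\begin{enumerate}
\item[(T1)] $\nu(I)+w(I)\le C|I|^c$ for every arc $I$.
\item[(T2)] $\sum_{I\in S}\xi(I)^2\le C\#S$ for every subtree $S$ of every grid, and $\sum_{I\in S}\chi(I)^2\le C\#S$ for every dyadic subtree.
\item[(T3)] For every separated family, and both sequences $(\alpha_i)$ that alternate between $\frac2{q+1}$ and $\frac{2q}{q+1}$,
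$$\sum_i\alpha_i\log\nu(J_i)\le\sum_i\log w(x_i,\ell_i)-cL+Cm.$$
\end{enumerate}
A tame measure has full support and no atoms. The three properties persist, with the same gauge, when $\nu$ is multiplied by a density bounded away from $0$ and $\infty$.

\begin{proposition}\label{tame}
Almost surely, the normalized measure $\nu_h$ is $q$-tame for any given $q\in(1,4/\gamma^2)$.
\end{proposition}

We first record two elementary facts. For numbers $b_I\ge0$ indexed by dyadic arcs,
\begin{equation}\label{hardy}
\sum_I\frac1{|I|}\int_I\Bigl(\sum_{I':\,x\in I'\subset I}b_{I'}\Bigr)^2dx\le C\sum_Ib_I^2.
\end{equation}
To see this, bound the square by $C\sum_{I'}(|I|/|I'|)^{1/2}b_{I'}^2$ and then sum over $I$ first.

The \emph{span} of a separated family in a grid is the subtree of arcs $I$ such that $x_i\in I$ and $|I|\ge y_i$ for some $i$.

\begin{lemma}\label{span}
The span has at most $CL$ elements. Its subsets $S_i=\{I\ni x_i:y_i\le|I|\le\ell_i\}$ are disjoint.
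\end{lemma}
\begin{proof}
Fix $y=2^{-j}$ and let $U=\bigcup_{y_i\le y}[x_i,x_i+y]$. The span has at most $2|U|/y$ arcs of length $y$. By separation, the last center preceding a point of $U$ also has $y_i\le y$. Hence $|U|\le\sum_{y_i\le y}(\ell_i\wedge y)$, and summing over $y$ gives the bound $C(L+m)$. For the second claim, $x_i$ is the last center in each arc of $S_i$.
\end{proof}

In the dyadic grid, $J_i$ is the smallest arc of $S_i$. We call the largest one $I_i$. By Cauchy--Schwarz, (T2) implies
\begin{equation}\label{cs}
\sum_i\bigl(\xi(J_i)+\xi(I_i)\bigr)\le C\sqrt{mL},\qquad\sum_i\sum_{I\in S_i}\xi(I)\le CL.
\end{equation}
An error $C\sqrt{mL}$ can always be absorbed into $-cL+Cm$ by changing the constants.

\subsection{White noise}

Let $\beta=\gamma/\sqrt2$ and $p=2/\beta^2=4/\gamma^2$. Let $W$ be white noise on the space of arcs, with intensity $\lambda=y^{-2}dx\,dy$ in terms of the center $x$ and the length $y<1$. For a set $V$ of arcs, put
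$$w_V=\exp\bigl(\beta W(V)-(1+\beta^2/2)\lambda(V)\bigr).$$
Let $V(x,y)$ be the set of arcs that contain $x$ and are longer than $y$. Let $\hat V(I)$ be the set of arcs that contain $I$. Their measures are $\log(1/y)$ and $\log(1/|I|)-1+|I|$. Our gauge is $w(x,y)=w_{V(x,y)}$, and we also use $\hat w(I)=w_{\hat V(I)}$. We have $\E w_V^t=e^{-\zeta(t)\lambda(V)}$, where
$$\zeta(t)=1+(t-1)(1-t/p).$$
In particular, $\zeta>1$ on $(1,p)$.

Let $\mu=\lim_{y\to0}y^{-1}w(x,y)dx$ be the associated multiplicative chaos. The field $W(V(\cdot,0))$ has covariance $-\log(r(1-r))-1$ at distance $r$, with Fourier coefficients $(2|j|)^{-1}+O(j^{-2})$. Those of the boundary trace of $h/\sqrt2$ are $(2|j|)^{-1}$. If we build both fields from the same standard Gaussians, their difference has coefficients of standard deviation $O(|j|^{-3/2})$, so it is continuous. Subcritical chaos does not depend on the regularization \cite{Sha}. After enlarging the probability space, $\nu_h$ therefore has a positive continuous density with respect to $\mu$. It suffices to prove (T1)--(T3) for $\mu$.

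Write $\mu(dx)=y^{-1}w(x,y)\mu^y(dx)$, where $\mu^y$ is built from the noise on arcs shorter than $y$. Set $Z_J=\mu^{|J|}(J)/|J|$. This variable depends only on the arcs shorter than $J$ that meet $J$. For $|J|\le1/2$ it has the law of a fixed variable $Z>0$, and $\E Z^t<\infty$ for $0<t<p$ \cite{Kah}.

Let $\omega(I)$ be the diameter of the set of values $\log w(J)$ and $\log\hat w(J)$, over arcs $J$ that are $16$-close to $I$. The increments of these Gaussian processes have variance at most $C(|x-x'|+|y-y'|)/|I|$. By the Dudley and Borell inequalities, $\omega(I)$ has Gaussian tails, uniformly in $I$. Also,
\begin{equation}\label{muwZ}
\bigl|\log\mu(J)-\log(w(J)Z_J)\bigr|\le\omega(J).
\end{equation}

The following lower tail bound is of a well-known type (compare \cite{DS}).

\begin{lemma}\label{lower}
$\PP(Z<e^{-u})\le Ce^{-cu^2}$ for $u>0$.
\end{lemma}
\begin{proof}
Divide an arc $J$ of length $y$ into $N=\lceil u^2\rceil$ equal arcs $J'$. Choose $z_0>0$ with $\PP(Z\ge z_0)\ge1/2$. Alternate variables $Z_{J'}$ are independent, so outside an event of probability $Ce^{-cN}$ at least $N/8$ of the $Z_{J'}$ are at least $z_0$. Let $\pi$ be the average of the normalized restrictions of $\mu^{y/N}$ to these arcs. Let $Y(x)=W(V(x,y/N)\setminus V(x,y))$. By Jensen's inequality,
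$$\log Z_J\ge\log(z_0/8)-\tfrac12\beta^2\log N+\beta\int Y\,d\pi.$$
The field $Y$ is independent of $\pi$, and its covariance is at most $\log(N\wedge(y/|x-x'|))$. Since $\pi(J')\le8/N$, the integral is conditionally a centered Gaussian of bounded variance.
\end{proof}

\subsection{Proof of Proposition \ref{tame}}

\emph{Property (T1).} Choose $1<t<t'<p$ with $t\zeta(t')/t'>1$. By H\"older's inequality, the $t$th moment of $e^{\omega(J)}w(J)(1+Z_J)$ is at most $C|J|^{1+c}$. Now use \eqref{muwZ} and the Borel--Cantelli lemma over dyadic $J$.

\medskip\noindent\emph{Property (T2).} For a dyadic subtree $S$, let $\Phi^2=\sum_{I\in S}(\omega(I)^2+\chi(I)^2)$. Since $\log w(x,e^{-t})$ is a Brownian motion with negative drift, $\E\Phi^2\le C\#S$. We claim that $\Phi$ is $C$-Lipschitz under shifts of the noise by $g\in L^2(\lambda)$.

Let $N_I$ be the set of arcs that are longer than $|I|/16$ and have an endpoint within $32|I|$ of the center of $I$. The sets of arcs that enter the definition of $\omega(I)$ all agree outside $N_I$. So the shift changes $\omega(I)$ by at most $b_I=\beta\int_{N_I}|g|\,d\lambda$. Since $\int_{N_I}(y/|I|)^{1/2}d\lambda\le C$, we have
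$$\sum_Ib_I^2\le C\sum_I\int_{N_I}(|I|/y)^{1/2}g^2\,d\lambda\le C\|g\|^2.$$
The last step uses that an arc lies in $N_I$ for boundedly many $I$ of each length. The shift changes $\log(w^*(x,|I|)/w(x,|I|))$ by at most $\sum_{x\in I'\subset I}b_{I'}$. The claim now follows from \eqref{hardy}.

Gaussian concentration gives $\PP(\Phi^2>A\#S)\le e^{-cA\#S}$ for large $A$. There are at most $4^n$ dyadic subtrees of size $n$. So almost surely, for all of them,
\begin{equation}\label{omega}
\sum_{I\in S}\bigl(\omega(I)^2+\chi(I)^2\bigr)\le C\#S.
\end{equation}

Next consider the $\#S+1$ maximal dyadic arcs $J$ not in $S$, and let $J^\circ$ be the second quarter of $J$. The variables $Z_{J^\circ}$ are independent. Lemma \ref{lower} and the same union bound give $\sum_J\log_+^2(1/Z_{J^\circ})\le C\#S$ for all $S$. If $J\subset I\in S$, then $\mu(I)\ge\mu(J^\circ)$, and hence
$$\log_+\frac{w(I)}{\mu(I)}\le\sum_{J\subset I'\subset I}\omega(I')+\log_+(1/Z_{J^\circ}).$$
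Average the square over $J\subset I$ with weights $|J|/|I|$. Then \eqref{hardy} and \eqref{omega} give
\begin{equation}\label{low}
\sum_{I\in S}\log_+^2\bigl(w(I)/\mu(I)\bigr)\le C\#S.
\end{equation}

Finally, let $S$ be a subtree of any grid. An arc that is $4$-close to $I\in S$ contains a dyadic arc of length $|I|/16$. Hence $\xi(I)$ is at most $\omega(I')+\log_+(w(I'')/\mu(I''))$ for some dyadic arcs $I',I''$ that are $16$-close to $I$. These arcs and their ancestors form a subtree of size at most $C\#S$, and each is used boundedly often. So \eqref{omega} and \eqref{low} prove (T2).

\medskip\noindent\emph{Property (T3).} Since $q<p$, we can choose $t$ so that both values of $t\alpha_i$ lie in $(1,p)$. Write $G_i=[x_i,x_{i+1}]$ and
$$Y=\prod_i\frac{(w(J_i)Z_{J_i})^{\alpha_i}}{\hat w(G_i)},\qquad g=\sum_i\bigl(\alpha_i1_{V(x_i,y_i)}-1_{\hat V(G_i)}\bigr).$$
An arc containing $j\ge2$ centers is longer than each of the corresponding $J_i$, and it contains exactly $j-1$ of the $G_i$. Consecutive $\alpha_i$ add up to $2$. It follows that $g$ takes only the values $\frac2{q+1},1,\frac{2q}{q+1}$ on $\bigcup_iV(x_i,y_i)$, and vanishes elsewhere. The same count shows that this union has measure
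$$\sum_i\bigl(\lambda(V(x_i,y_i))-\lambda(\hat V(G_i))\bigr)\ge L.$$
The $Z_{J_i}$ depend on disjoint sets of arcs, on which $g=0$. So for some $\eps>0$,
$$\E Y^t\le C^m\exp\Bigl(-\int\zeta(tg)\,d\lambda\Bigr)\le C^me^{-(1+3\eps)L}.$$

We now count families. We may relabel so that $\ell_m\ge1/m$. Write
$$e^{-(1+2\eps)L}=\prod_i(y_i/\ell_i)^\eps(y_{i+1}/\ell_i)^{1+\eps}.$$
Given $J_i$, there are at most $C2^b$ choices of $J_{i+1}$ with $\ell_i/y_i\in[2^a,2^{a+1})$ and $\ell_i/y_{i+1}\in[2^b,2^{b+1})$, where $a,b\ge0$. So the $i$th factor has a bounded sum over $J_{i+1}$. The $m$th factor is at most $(my_1)^{1+\eps}$, which is summable over $J_1$. Thus the sum of $e^{-(1+2\eps)L}$ over families of size $m$ is at most $C^m$.

For large $A$, the sum of $A^{-m}e^{\eps L}Y^t$ over all families therefore has finite mean. So almost surely $\log Y\le-cL+Cm$ for all families. Passing from $\log Y$ to (T3) costs at most $\sum_i(2\omega(J_i)+\omega(I_i))$. This is at most $C\sqrt{mL}$ by \eqref{omega} and Lemma \ref{span}. \qed

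\section{Necks and energies on one surface}\label{s.necks}

In this section $\nu$ is a fixed $q$-tame measure. Let $d(x,x')$ be the smaller of the $\nu$-masses of the two arcs between $x$ and $x'$. Let
$$D(x,x')=w^*(x,|x-x'|)\vee w^*(x',|x-x'|),\qquad D(x,x)=0.$$
Two points face each other across a neck when $D$ is much smaller than $d$.

\subsection{Partitions}

\begin{lemma}\label{partition}
Let $A_1,\dots,A_m$ be a partition of $\T$ into an even number of consecutive arcs. There is a separated family with $3J_i\subset A_i$ such that, for both sequences $(\alpha_i)$,
\begin{equation}\label{part1}
\sum_i\alpha_i\log\nu(A_i)\le\sum_i\log w(x_i,\ell_i)-cL+Cm.
\end{equation}
Moreover,
\begin{equation}\label{part2}
L+\sum_i\Bigl|\log\frac{\nu(A_i)}{w(J_i)}\Bigr|\le Cm+C\sum_i\Bigl|\log\frac{\nu(A_{i+1})}{\nu(A_i)}\Bigr|.
\end{equation}
\end{lemma}
\begin{proof}
The maximal dyadic arcs $J$ with $3J\subset A_i$ cover the interior of $A_i$, and there are boundedly many of each length. So for $\eps>0$, one of them satisfies $\nu(J_i)\ge c_\eps(y_i/|A_i|)^\eps\nu(A_i)$. Since $|A_i|\le\ell_{i-1}+\ell_i$, we have $\sum\log(|A_i|/y_i)\le3L$. For small $\eps$, (T3) now gives \eqref{part1}.

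Averaging the two sequences shows that \eqref{part1} also holds with $\alpha_i\equiv1$. We have $w(x_i,\ell_i)\le e^{\xi(I_i)}(\nu(A_i)+\nu(A_{i+1}))$. Together with \eqref{cs}, this gives the bound on $L$ in \eqref{part2}. In the same way,
$$\sum_i\log\frac{\nu(A_i)}{w(J_i)}\le\sum_i\log\frac{w(x_i,\ell_i)}{w(J_i)}+Cm\le CL.$$
The $i$th term on the left is at least $-\xi(J_i)$. So the sum of the absolute values is also at most $CL$.
\end{proof}

\subsection{The neck inequality}

\begin{lemma}\label{matching}
Consider a separated family of size $2k$, and an abstract tree with vertex set $\{x_2,x_4,\dots,x_{2k}\}$. Suppose that the endpoints of each edge $e$ can be joined by at most three steps $(z,z')$, each with $d(z,z')\wedge D(z,z')\le r_e$. Then
$$\sum_{i=1}^{2k}\log w(x_i,\ell_i)\le2\sum_e\log r_e+C\sqrt{kL}.$$
\end{lemma}
\begin{proof}
We use a random grid, a device from harmonic analysis \cite{NTV}. For $z\ne z'$, let $z\sqcup z'$ be the smallest grid arc containing both points. Let $j(z,z')$ be the least integer $j\ge0$ with $2^{-j}|z\sqcup z'|\le|z-z'|$. For a uniformly rotated grid, $\PP(j>u)\le C2^{-u}$. So we can fix a grid such that
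\begin{equation}\label{over}
\sum(1+j)^3\le Ck,
\end{equation}
where the sum is over all steps and all pairs $(x_i,x_{i+1})$. Cut $\T$ at the base point of this grid.

Call a grid arc a \emph{fork} if both of its halves contain a center. The forks are exactly the $2k-1$ distinct arcs $x_i\sqcup x_{i+1}$ that come from consecutive centers of the cut circle. Let $P(z,z')$ be the path from $z$ to $z'$ in the grid. It consists of the grid arcs inside $z\sqcup z'$ that contain $z$ or $z'$.

We claim that each edge $\{x,x'\}$ can be assigned two forks on $P(x,x')$, with no fork used twice. By Hall's theorem, it suffices to show that the paths of any $n$ edges cover at least $2n$ forks. We may assume that the union of these paths is connected. The edges have at least $n+1$ endpoints, and the union contains the path between any two of them. List $n+1$ endpoints in order, and insert an odd-indexed center between each consecutive two. Consecutive members of the new list determine $2n$ distinct forks, all in the union. This proves the claim.

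Suppose that $v=x_i\sqcup x_{i+1}$ is assigned to $e$. Then $v\in P(z,z')$ for a step of $e$, say with $z\in v$. Descend from $v$ toward $z$ until reaching an arc $v'$ with $|v'|\le|z-z'|$. We have $w(z,|v'|)\le D(z,z')$. Also, one of the two arcs of length $|v'|$ ending at $z$ has mass at most $d(z,z')$. Hence $w(v')\le e^{\xi(v')}r_e$. Descend also from $v$ toward $x_i$ until the length is at most $\ell_i$. Then $\log w(x_i,\ell_i)-\log r_e$ is at most the sum of $\xi$ over these two chains.

Write each chain as $v_1\supset v_2\supset\cdots$. A given arc is the $n$th member of at most two chains. All the chains, together with the span, lie in a subtree $S$ of size at most $CL$. By Cauchy--Schwarz, \eqref{over} and (T2), the total error is at most
$$\Bigl(\sum_{\text{chains}}\sum_nn^2\Bigr)^{1/2}\Bigl(\sum_{\text{chains}}\sum_n\frac{\xi(v_n)^2}{n^2}\Bigr)^{1/2}\le C\sqrt k\Bigl(\sum_{I\in S}\xi(I)^2\Bigr)^{1/2}\le C\sqrt{kL}.$$
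The two unassigned indices $i$ have $w(x_i,\ell_i)\le C$ by (T1).
\end{proof}

Now take points $t_1,\dots,t_k\in\T$ and radii $\delta_i\in(0,1/4]$. Define
\begin{equation}\label{rho}
\rho(x)=\min_i\bigl(d(x,t_i)+\delta_i\bigr),\qquad R_i=\min_{j<i}\bigl(d(t_i,t_j)+\delta_j\bigr),\qquad R_1=1.
\end{equation}
Then
\begin{equation}\label{length}
\Lambda:=\frac12\int\frac{d\nu}\rho=\sum_i\log_+(R_i/\delta_i)+O(k).
\end{equation}
Indeed, before $t_i$ is added, $\rho$ lies between $R_i-d(\cdot,t_i)$ and $R_i+d(\cdot,t_i)$. So adding $t_i$ increases the integral by an amount between $2\log(1+R_i/(2\delta_i))-2$ and $2\log_+(R_i/\delta_i)$.

Let $\Gamma(r)$ be the graph on $\{i:\delta_i\le r\}$ in which $i$ and $j$ are adjacent if there are $x,x'$ with
$$d(t_i,x)\le r,\qquad D(x,x')\le r,\qquad d(x',t_j)\le r.$$
Let $n(r)$ be its number of components. The next proposition limits the extent to which necks can reduce this number. It is the source of the sharp constant.

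\begin{proposition}\label{neck}
$\displaystyle\int_0^1n(r)\frac{dr}r\ge\frac q{q+1}\Lambda-Ck$.
\end{proposition}
\begin{proof}
Go through the points in order of increasing radius, and discard $t_i$ if it is within $4\delta_i$ of a point already kept. By \eqref{length}, with the discarded points listed last, this changes $\Lambda$ by $O(k)$. Let $n'$ be the count for the kept points. Replacing each vertex of a path by a nearby kept one shows that
$$n(r)\ge n'(5r)-\#\{i:r<\delta_i\le5r\}.$$
We may therefore assume that $d(t_i,t_j)\ge4(\delta_i\vee\delta_j)$ for $i\ne j$.

Label the points cyclically, and let $g_i=\nu[t_i,t_{i+1}]$, with $g_1=1$ if $k=1$. On this arc the minimum defining $\rho$ is attained at one of the two ends. Hence
\begin{equation}\label{Lg}
\Lambda\le\sum_i\log(g_i/\delta_i)+k.
\end{equation}
For a pair $e$, let $r_e$ be the infimum of the $r$ for which $e$ is an edge of $\Gamma(r)$. Take a minimal spanning tree for these weights. Then
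\begin{equation}\label{mst}
\int_0^1n(r)\frac{dr}r=\sum_e\log r_e-\sum_i\log\delta_i.
\end{equation}

Apply Lemma \ref{partition} to the $k$ arcs $\{d(\cdot,t_i)\le\delta_i\}$ and the $k$ arcs between them. The latter have mass at least $g_i/2$, and we give them the larger value of $\alpha$. Lemma \ref{matching} applies to the centers in the former, with $4r_e$ in place of $r_e$. Combining the two lemmas gives
$$\frac{2q}{q+1}\sum_i\log g_i+\frac2{q+1}\sum_i\log\delta_i\le2\sum_e\log r_e+Ck.$$
Subtract $2\sum\log\delta_i$ from both sides and use \eqref{Lg} and \eqref{mst}.
\end{proof}

\subsection{Dirichlet energy}

For $u:\T\to\mathbb R$, let
$$\cE(u)=\iint\frac{|u(x)-u(x')|^2}{|x-x'|^2}\,dx\,dx'.$$
This is comparable to $\sum_j|j||\hat u(j)|^2$ and to the Dirichlet integral of the harmonic extension of $u$. For a measure $\sigma$, let $\sigma(x,x')$ be the mass of the Euclidean shortest arc between $x$ and $x'$.

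\begin{lemma}\label{energy}
Let $\sigma$ be a nonatomic measure of full support with $1\le\sigma(\T)<\infty$. Suppose that any two adjacent arcs of equal $\sigma$-mass at most $1$ have $\nu$-masses within a factor $A$. The following hold with $C$ depending only on $\nu$ and $A$.
\begin{enumerate}
\item[(a)] $\iint(1\wedge\sigma(x,x'))^2|x-x'|^{-2}dx\,dx'\le C\sigma(\T)$.
\item[(b)] Let $\rho>0$ be a function such that $\nu(J)\le A\rho(x)$ for all arcs $J\ni x$ with $\sigma(J)\le1$. Suppose that
$$|u(x)-u(x')|\le\min\Bigl\{\sigma(x,x'),\ 1+\log_+\frac{D(x,x')}{\rho(x)\wedge\rho(x')}\Bigr\}.$$
Then $\cE(u)\le C\sigma(\T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\eps\le1$, divide $\T$ into an even number $m\le C\sigma(\T)/\eps$ of arcs of equal $\sigma$-mass at most $\eps/3$. By \eqref{part2}, the associated separated family has $L\le Cm$. Every dyadic arc with $\sigma(I)\ge\eps$ lies in its span. So there are at most $C\sigma(\T)/\eps$ such arcs, and
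\begin{equation}\label{count}
\sum_I\bigl(1\wedge\sigma(3I)\bigr)^2\le C\sigma(\T).
\end{equation}
Assign each pair $(x,x')$ to the dyadic arc $I\ni x$ with $|I|/2<|x-x'|\le|I|$. Part (a) follows.

For (b), let $S$ be the subtree of arcs with $\sigma(3I)\ge1$. By \eqref{count}, $\#S\le C\sigma(\T)$, and the pairs assigned to arcs outside $S$ contribute at most $C\sigma(\T)$. By symmetry, it remains to consider pairs with $\rho(x)\le\rho(x')$ that are assigned to some $I\in S$. The largest dyadic arc $J\ni x$ outside $S$ has $\nu(J)\le A\rho(x)$. Hence
$$\log\frac{w(I)}{\rho(x)}\le\log A+\sum_{I'\in S:\,x\in I'\subset I}\xi(I').$$
Also,
$$\log\frac{D(x,x')}{w(I)}\le\xi(I)+\log\frac{w^*(x,|I|)}{w(x,|I|)}+\log\frac{w^*(x',|I|)}{w(x',|I|)}.$$
Square these bounds, average over $I\times3I$, and sum over $I\in S$. Now apply \eqref{hardy}, and apply (T2) to the subtree formed by the arcs of $S$ and their neighbors. The result is at most $C\#S$.
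\end{proof}

If $\rho\le1$ is positive and $1$-Lipschitz for $d$, then $\sigma=\nu/\rho$ satisfies the hypotheses on $\sigma$ and $\rho$ with $A=e^2$. The reason is that $\log\rho$ varies by at most $\sigma(J)$ on an arc $J$.

\section{Conformal welding below the threshold}\label{s.below}

By Proposition \ref{tame}, applied to rational $q$, it suffices to prove Theorem \ref{below} in the following deterministic setting. The measure $\nu_a$ is $q_a$-tame for $a=1,2$, the gluing satisfies \eqref{qs}, and
$$K<K'<\sqrt{q_1q_2}.$$
Identify the two circles by $\phi$. The resulting circle carries two copies $d_a,D_a,\cE_a$ of the objects of Section \ref{s.necks}. Our main task is the following.

\begin{proposition}\label{test}
For all large $n$ and all $t\in\T$ there is a function $u\ge0$, Lipschitz for $d_1$, such that $u\ge cn$ on $\{d_1(\cdot,t)\le e^{-n}\}$ and
$$\cE_1(u)+\cE_2(u)\le Cn,\qquad\int u\,d\nu_1\le C\log n.$$
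\end{proposition}

\subsection{Orbits of balls}

We need a way to convert radii from one metric to the other. Consider the $\nu_2$-mass of the arc with $\nu_1$-mass $r$ and $\nu_1$-midpoint $t$. Interpolate its logarithm linearly in $\log r$, on a sufficiently coarse fixed mesh. By \eqref{qs}, this gives a comparable increasing bijection $\theta_t$ of $(0,1]$ whose logarithmic slopes lie in $[1/K',K']$. Also by \eqref{qs}, intersecting arcs of comparable $\nu_1$-mass have comparable $\nu_2$-mass. Hence for $r\le1/4$,
\begin{equation}\label{theta}
d_2(x,t)\asymp\theta_t(d_1(x,t)),\qquad d_2(x,t)+\theta_t(r)\asymp\theta_x\bigl(d_1(x,t)+r\bigr).
\end{equation}

A \emph{ball} is a center $t$ together with two radii $r^1$ and $r^2=\theta_t(r^1)$. Superscripts on radii always name the metric. Take a list of $k$ balls with centers $t_i$ and radii $\delta_i^a\le1/4$. Define $\rho_a$, $R_i^a$ and $\Gamma_a(r)$ in each metric, as in Section \ref{s.necks}. By \eqref{theta},
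\begin{equation}\label{compat}
\rho_2(x)\asymp\theta_x(\rho_1(x)),\qquad R_i^2\asymp\theta_{t_i}(R_i^1).
\end{equation}

Let $\cT_i$ be the set of balls centered at $t_i$ that have $r^1\ge\delta_i^1$ and have $r^a<R_i^a$ for at least one $a$. Let $\cT$ be the disjoint union of the intervals $\cT_i$. It carries two measures $dr^a/r^a$, written $|\cdot|_a$, which agree up to a factor $K'$. By \eqref{length} and \eqref{compat},
\begin{equation}\label{Tlength}
|\cT|_a=\frac12\int\frac{d\nu_a}{\rho_a}+O(k).
\end{equation}

Two elements of $\cT$ are \emph{$a$-equivalent} if they have the same radius $r^a=r$ and their indices lie in the same component of $\Gamma_a(r)$. For $r<1$ every component yields an $a$-class, because its least index $i$ has $R_i^a>r$. An \emph{orbit} is a class of the equivalence relation generated by these two. Both relations are given by finitely many maps that are piecewise linear in $\log r$, so all sets below are Borel.

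The next lemma is in the spirit of Levitt's work on generating an equivalence relation \cite{Lev}. It is the only place where we use $K<K_c$.

\begin{lemma}\label{generate}
If a Borel set $\Omega\subset\cT$ meets every orbit, then $|\cT|_1\le C(|\Omega|_1+k)$.
\end{lemma}
\begin{proof}
Give each ball a rank, namely the least number of $1$- or $2$-equivalences needed to reach $\Omega$. Let $E_a$ be the set of balls whose $a$-class contains a ball of smaller rank. Then $\cT=\Omega\cup E_1\cup E_2$, and every $a$-class has a member outside $E_a$. Proposition \ref{neck} and \eqref{Tlength} give
$$|\cT\setminus E_a|_a\ge\frac{q_a}{q_a+1}|\cT|_a-Ck.$$
Equivalently, $q_a|E_a|_a\le|\cT\setminus E_a|_a+Ck$. Thus
$$q_1|E_1|_1\le K'|E_2|_2+|\Omega|_1+Ck,\qquad q_2|E_2|_2\le K'|E_1|_1+K'|\Omega|_1+Ck.$$
Since $K'^2<q_1q_2$, the lemma follows.
\end{proof}

For a ball $B$ with center $t$, let $b_B(x)$ be $2-d_1(x,t)/r^1$, truncated to $[0,1]$. By \eqref{theta}, we can fix $M\ge10$ so that, for both $a$,
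\begin{equation}\label{bump}
b_B(x)=1\text{ if }d_a(x,t)\le2r^a/M,\qquad b_B(x)=0\text{ if }d_a(x,t)\ge Mr^a/3.
\end{equation}
Call $B\in\cT_i$ \emph{regular} if, for both $a$, we have $Mr^a\le R_i^a$ and
\begin{equation}\label{regular}
d_a(t_i,t_j)+\delta_j^a\notin(r^a/M,Mr^a)\quad\text{for all }j.
\end{equation}
Among balls of $\cT$ with a common radius $r^a=r$, those with $Mr\le R_i^a$ have centers at least $(M-1)r$ apart. In particular, the bumps $b_B$ of regular balls with a common radius $r^a$ have disjoint supports.

\begin{lemma}\label{good}
There is a constant $N$ with the following property. Let $\cG$ be the union of the orbits that have at most $N$ elements, all of them regular. Then $|\cG|_1\ge c|\cT|_1-Ck$.
\end{lemma}
\begin{proof}
Let $\cT^{\le N}$ be the union of the orbits with at most $N$ elements. Cut $\cT$ into short intervals and select each independently with probability $\eps$. Let $\Omega$ consist of the selected intervals and all orbits that miss them. As the mesh tends to zero, dominated convergence gives
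$$\limsup\E|\Omega|_1\le\bigl(\eps+(1-\eps)^N\bigr)|\cT|_1+|\cT^{\le N}|_1.$$
Take $\eps$ small and then $N$ large. Lemma \ref{generate} gives $|\cT^{\le N}|_1\ge c|\cT|_1-Ck$.

For $E\subset\cT^{\le N}$, let $[E]$ be the union of the orbits that meet $E$. Passing to the union of the $a$-classes that meet $E$ multiplies $|E|_a$ by at most $N$. Iterating at most $N$ times gives
\begin{equation}\label{sat}
\bigl|[E]\bigr|_1\le C|E|_1.
\end{equation}
It therefore suffices to show that the irregular balls have measure at most $Ck$.

Fix $a$ and drop it from the notation. The balls with $Mr>R_i$ have measure at most $Ck$, by \eqref{compat}. Among the others of radius $r$, at most three have center within $Mr$ of any given point. Suppose that one of these violates \eqref{regular}. There are two cases.

In the first case, $\delta_j\in(r/(2M),Mr)$ and $d(t_i,t_j)<Mr$. For each $j$, such balls have bounded measure. In the second case, $d(t_i,t_j)\in(r/(2M),Mr)$. The centers cut $\T$ into at most $k$ gaps, and the masses $g$ of the gaps within $Mr$ of $t_i$ then satisfy $\sum g/r\ge1/(2M)$. When we integrate this sum over the balls, each gap contributes at most $3\int_{g/M}^\infty gr^{-2}dr=3M$. So these balls also have measure at most $Ck$.
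\end{proof}

\subsection{Proof of Proposition \ref{test}}

\emph{Choosing the list.} Let $M_0$ be a large constant. None of the constants above depends on it. Start with the ball that has $t_1=t$ and $\delta_1^1=e^{-n}$. As long as the current list violates
\begin{equation}\label{closed}
\rho_a(x')\le M_0\bigl(\rho_a(x)\vee D_a(x,x')\bigr)
\end{equation}
for some $a,x,x'$, append the ball with $t_i=x'$ and $\delta_i^a=\rho_a(x)\vee D_a(x,x')$. Both of its radii are at most $1/4$ if $M_0$ is large.

The new index is adjacent to an earlier one in $\Gamma_a(r)$ for every $r\ge\delta_i^a$. So every ball of $\cT_i$ is $a$-equivalent to a ball with smaller index, and $\cT_1$ meets every orbit. Also $|\cT_1|_1=n$ and $|\cT_i|_a\ge\log M_0$. At every stage we therefore have, by Lemma \ref{generate},
$$|\cT|_1\le C(n+k),\qquad k\le1+K'|\cT|_1/\log M_0.$$
For large $M_0$ the procedure must stop. It leaves a list that satisfies \eqref{closed}, with $|\cT|_1\le Cn$ and $k\le1+Cn/\log M_0$. Fix $M_0$ so large that Lemma \ref{good} gives $|\cG|_1\ge cn$. Since $\cG=[\cG\cap\cT_1]$, \eqref{sat} gives $|\cG\cap\cT_1|_1\ge cn$.

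\medskip\noindent\emph{The function.} Define
$$u(x)=\int_{\cG}\ \sum_{B'\in[B]}b_{B'}(x)\ |dB|_1.$$
By \eqref{sat}, we can also write $u=\int_\cG b_B\,\vartheta(B)\,|dB|_1$ with $1\le\vartheta\le C$. The balls of $\cG\cap\cT_1$ show that $u\ge cn$ on $\{d_1(\cdot,t)\le e^{-n}\}$.

At a given $x$, at most one bump of each radius $r^1$ is nonzero, and only radii $r^1\ge\rho_1(x)/3$ occur. Hence
\begin{equation}\label{near}
u\le C\log(3/\rho_1),\qquad|du|\le C\sigma,\qquad\text{where }\sigma=\nu_1/\rho_1.
\end{equation}
By \eqref{Tlength}, $\sigma(\T)\le Cn$. Jensen's inequality now gives $\int u\,d\nu_1\le C\log n$.

\medskip\noindent\emph{Cancellation across necks.} Fix $a$ and drop it from the notation. Suppose that $\rho(x)\le\rho(x')$, and let $r_*=M(\rho(x')\vee D(x,x'))$. Let $\mathcal C\subset\cG$ be an $a$-class of radius $r\ge r_*$. We claim that
\begin{equation}\label{cancel}
\sum_{B\in\mathcal C}b_B(x)=\sum_{B\in\mathcal C}b_B(x').
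\end{equation}

Choose $j$ with $d(x,t_j)+\delta_j\le r/M$. By \eqref{bump} and \eqref{regular}, the left side equals $1$ if some ball of $\mathcal C$ has $d(t_i,t_j)+\delta_j\le r/M$, and equals $0$ otherwise. In the first case, $j$ lies in the component of $\Gamma(r)$ that defines $\mathcal C$.

Conversely, suppose that $j$ lies in this component. If $R_j\le r$, pass to an earlier index $j'$ with $d(t_j,t_{j'})+\delta_{j'}\le r$, and repeat. We stay in the component and end at an index $i$ with $\delta_i\le r<R_i$. This gives a ball of $\mathcal C$, which is regular. Going back along the chain, \eqref{regular} shows one step at a time that each index $l$ on it has $d(t_i,t_l)+\delta_l\le r/M$. So the first case holds.

The left side of \eqref{cancel} is thus the indicator that $j$ lies in the component. The same holds for $x'$ and its index. These two indices are equal or adjacent in $\Gamma(r)$, which proves \eqref{cancel}.

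Each orbit is a disjoint union of $a$-classes. So only radii between $\rho(x)/M$ and $r_*$ contribute to $u(x)-u(x')$, with at most two balls of each radius. By \eqref{closed},
\begin{equation}\label{far}
|u(x)-u(x')|\le C\log\frac{Mr_*}{\rho(x)}\le C\Bigl(1+\log_+\frac{D(x,x')}{\rho(x)}\Bigr).
\end{equation}

The pair $(\sigma,\rho_1)$ satisfies the hypotheses of Lemma \ref{energy} for $\nu_1$. By \eqref{qs} and \eqref{compat}, the pair $(\sigma,\rho_2)$ satisfies them for $\nu_2$. So \eqref{near} and \eqref{far} give $\cE_a(u)\le Cn$ for both $a$. \qed

\subsection{Conclusion of the welding proofs}

\begin{proof}[Proof of Theorem \ref{below}]
Let $H_1=F_1$ and $H_2=F_1\circ\phi^{-1}$. These circle homeomorphisms are H\"older continuous, by (T1) and \eqref{qs}. Their lifts are increasing, so $\int(H_a(x+y)-H_a(x))^2dx\le C|y|^{1+c}$. Hence the difference quotients of $H_a$ lie in $L^2(\T\times[-\frac12,\frac12])$.

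Convolving with Poisson kernels gives analytic diffeomorphisms $H_{a,j}\to H_a$ whose difference quotients converge in $L^2$. By generalized dominated convergence,
\begin{equation}\label{approx}
\cE(v\circ H_{a,j})\to\cE(v\circ H_a)\quad\text{for every Lipschitz }v.
\end{equation}
The analytic gluing $H_{2,j}^{-1}\circ H_{1,j}$ has a welding $(f_j,g_j)$, which we normalize by $f_j(0)=0$ and $g_j(z)=z+O(1)$. Its curve $\eta_j=f_j\circ H_{1,j}^{-1}=g_j\circ H_{2,j}^{-1}$ is analytic. By the area theorem, the curves $\eta_j$ and the points $g_j(2)$ are uniformly bounded.

Write the function of Proposition \ref{test} as $u=v\circ F_1$. Extend $v\circ\eta_j^{-1}$ harmonically to both sides of the curve, and call the result $U_j$. It is continuous and locally in $W^{1,2}$. By \eqref{approx}, its Dirichlet integral is at most $Cn$ for large $j$. The measure $dH_2$ has finite logarithmic energy, so Cauchy--Schwarz for Fourier coefficients gives
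$$\int v\circ H_2\,dx\le\int v\circ H_2\,dH_2+C\cE_2(u)^{1/2}\le C\sqrt n.$$
By Harnack's inequality, for large $j$ we have $U_j\le C\sqrt n$ on $E'=g_j(\{|z|\ge2\})$. On the other hand, $U_j\ge cn$ on $E=\eta_j(\{s:|s-F_1(t)|\le e^{-n}\})$.

Teichm\"uller's estimate \cite[Lemma 7.38]{Vuo} says that the capacity between a continuum $E$ and an unbounded closed connected set $E'$ is at least $c/\log(2+\operatorname{dist}(E,E')/\operatorname{diam}E)$. Here that capacity is at most $C/n$. Hence
$$\limsup_{j\to\infty}\operatorname{diam}E\le Ce^{-cn},$$
uniformly in $t$. A subsequence of $\eta_j$ therefore converges uniformly to a H\"older loop $\eta$.

By the maximum principle, $f_j$ and $g_j$ converge uniformly along this subsequence. The limits $f,g$ have boundary values $\eta\circ H_1$ and $\eta\circ H_2$. So they are H\"older up to $\T$, and $f=g\circ\phi$ there. The normalization makes $g$ conformal. Then $\eta$ is nonconstant, so $f$ is conformal too. By Hurwitz's theorem, $f(\D)$ and $g(\D^*)$ are disjoint.

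Suppose that $f(x)=f(x')=z$ for distinct $x,x'\in\T$. The chord from $x$ to $x'$ maps to a Jordan curve, and the two parts of $\D$ map to its opposite sides. The domain $g(\D^*)$ lies on one side. The part of $\D$ that maps to the other side has a boundary arc in $\T$ whose image lies in the closures of both sides, but not in $f(\D)$. So $f\equiv z$ on that arc, which is impossible. Thus $\eta$ is a Jordan curve and $(f,g)$ is a welding.

Jones and Smirnov \cite{JS} proved that the boundary of a domain with a H\"older Riemann map is removable for continuous $W^{1,2}$ functions, and is conformally removable. Two weldings of $\phi$ differ by a homeomorphism of the sphere that is conformal off the curve. They therefore differ by a M\"obius map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wedges}]
Away from the origin, a wedge field is a free boundary GFF plus a continuous function. Near the origin it is a GFF plus $-\gamma_a\log|\cdot|$. Up to a continuous function, this is the GFF seen from a point sampled from its boundary measure, under a law absolutely continuous with respect to the original one \cite[Section 1.6]{She}. So almost surely every finite boundary point has a M\"obius chart in which quantum length agrees locally with a multiple of a $q_a$-tame measure.

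Restrict the gluing to a small closed arc, and work in length coordinates. Extend it to the complementary arc by its mirror image, rescaled affinely. This preserves \eqref{qs} with the same $K$, since every arc has length comparable to that of its folded image. The welding constructed above now provides a chart across the seam. Sobolev removability, applied after multiplication by a cutoff, shows that any two such charts are conformally compatible.
\end{proof}

\section{Failure of welding above the threshold}\label{s.above}

\subsection{Every arc contains a deep neck}

Let $\nu$ be the normalized boundary measure with parameter $\gamma\in(0,2)$, and let $p=4/\gamma^2$. We use the tail estimate $\PP(Z>z)\asymp z^{-p}$ as $z\to\infty$ \cite{Won}.

\begin{lemma}\label{deep}
Fix $p'>p$. Almost surely, the following holds for all large integers $s$ and all arcs $A$ with $e^{-s\log s}\le\nu(A)\le1/2$. Put $T=s^{3/4}$ and $r=\nu(A)e^{-s-T}$. There is an arc $P\subset A$ with $\nu(P)\ge re^{s/p'}$ such that the function
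$$\Pi(x)=T^{-1}\log\bigl(r/d(x,P)\bigr),\quad\text{truncated to }[0,1],$$
satisfies $\cE(\Pi)\le s^{-1/3}$.
\end{lemma}
\begin{proof}
\emph{One trial.} Let $N=\lceil10T\rceil$. For a dyadic arc $J$ of length $y\le1/2$, let $J'$ be the concentric arc of length $2^{-N}y$, and let $P=3J'$. For $2\le i\le N$, let $ym_\pm(i)$ be the $\mu^y$-masses of the two arcs of length $2^{-i}y$ adjacent to $P$. Consider the event that, for both signs and all relevant $i$,
$$|\log m_\pm(2)|,\quad\Bigl|\log\frac{m_\pm(i+1)}{m_\pm(i)}\Bigr|,\quad\Bigl|\log\frac{m_+(i)}{m_-(i)}\Bigr|\ \le\ \log^2s,$$
$$m_\pm(N)\le2^{-N/2},\qquad\inf_{x\in J'}\frac{w(x,|J'|)}{w(x,y)}\ge e^{-2N}.$$
Its probability tends to one. To see this, let $x_J$ be the center of $J$. Then $\log(w(x_J,2^{-i}y)/w(J))$ is a Gaussian random walk with drift $-(1+\beta^2/2)\log2$. It differs from $\log m_\pm(i)$ by at most two oscillations $\omega$ and a variable with the law of $|\log Z|$. All of these have exponential tails.

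This event is independent of $Z_{J'}$, which depends only on short arcs inside $P$. Fix $p''\in(p,p')$, and call $J$ \emph{successful} if the event occurs and $Z_{J'}\ge e^{s/p''}$. For some $\eps>0$, success has probability at least $e^{-(1-2\eps)s}$. It depends only on the arcs shorter than $J$ that meet $J$.

\emph{Many trials.} For integers $1\le n,j\le s^2$, call $J$ an $(n,j)$-\emph{candidate} if $|J|=2^{-n}$ and $|\log w(x,|J|)+j|\le\log s$ for all $x\in J$. Condition on the noise on arcs longer than $2^{-n}$. This determines the candidates, and the successes of nonadjacent candidates are independent. A given run of $\lceil e^{(1-\eps)s}\rceil$ consecutive candidates contains no success with probability at most $\exp(-e^{\eps s}/3)$. There are at most $s^42^{s^2}$ runs in all. So almost surely, for large $s$, every such run contains a success.

Divide $A$ into an odd number $e^s+O(1)$ of arcs of equal mass. Apply Lemma \ref{partition} to these arcs and the complement of $A$. The right side of \eqref{part2} is at most $Ce^s$. By \eqref{part2} and \eqref{cs}, at least half of the $J_i\subset A$ satisfy $w(J_i)\asymp\nu(A)e^{-s}$ and $\xi(J_i)\le C$. By (T1), their generations are at most $s^2$. So $A$ contains at least $e^s/(4s^2)$ candidates of a single type $(n,j)$ with $e^{-j}\asymp\nu(A)e^{-s}$. It therefore contains a successful one, $J$.

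\emph{The estimates.} On $J$, the measure $\nu$ equals $\nu(A)e^{-s}\mu^y/y$ up to a factor $Cs$. Hence $\nu(P)\ge\nu(A)e^{-s+s/p''-2N}/(Cs)\ge re^{s/p'}$.

The adjacent arcs with $i=2$ have $\nu$-mass more than $r$, and those with $i=N$ have $\nu$-mass less than $re^{-T}$. Let $Y(x)$ be the Euclidean distance from $x$ to $P$, truncated to $[2^{-N}y,y/4]$. The bounds on the ratios of the $m_\pm(i)$ give
$$T|\Pi(x)-\Pi(x')|\le C\log^2s\,\bigl(1+|\log Y(x)-\log Y(x')|\bigr).$$
We also have $T|d\Pi|\le2\sigma$, where $\sigma=\nu/\rho$ and $\rho=d(\cdot,\partial P)+re^{-T}$. So the $1$ in the last display may be replaced by $1\wedge\sigma(x,x')$.

Now $\sigma(\T)\le Cs\log s$. Also $\cE(\log Y)\le CN$, because the truncated logarithm of the planar distance to $P$ has Dirichlet integral $O(N)$. Lemma \ref{energy}(a) gives $\cE(\Pi)\le CT^{-2}s\log^5s\le s^{-1/3}$.
\end{proof}

Call $P$ a \emph{bulb}. At each endpoint it has a \emph{window}, consisting of the points outside $P$ at quantum distance between $re^{-T}$ and $r$ from that endpoint. Give each window the probability measure that is uniform in the logarithm of this distance. Then $d\Pi$ is the difference of the two window measures.

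\subsection{Proof of Theorem \ref{above}}

Choose rationals $p_a'>4/\gamma_a^2$ and a number $K'$ with $\sqrt{p_1'p_2'}<K'<K$. We work in the coordinates $F_a$, so that lengths are quantum lengths. View each circle as the real axis in its own copy of the cylinder $\mathbb C/\mathbb Z$. We will construct a $K$-quasiconformal map between the cylinders that is symmetric about the real axis and is the identity outside one disc. Conjugation by $e^{2\pi iz}$ turns it into a self-map of $\D$.

\medskip\noindent\emph{The construction.} At stage $j$ we have a map and a bulb $P_j$, with parameters $s_j,T_j,r_j$ and a distinguished endpoint $t_j$. The bulb belongs to $\nu_a$, where $a=1$ for odd $j$ and $a=2$ for even $j$. Viewed from cylinder $a$, the map is a similarity from the disc $\Delta_j=B(t_j,R)$, with $R=|P_j|/4$, onto a disc $B(t^*,R^*)$. We start with the identity map and a bulb with $s_1$ large inside an arc of length $1/4$.

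Put $e_j=\log(|P_j|/r_j)$, so that $s_j/p_a'\le e_j\le s_j+T_j$. Let $s_{j+1}=\lceil K'e_j\rceil$. Apply Lemma \ref{deep} to the other measure, with $s=s_{j+1}$ and $A=(t^*-\eps R^*,t^*+\eps R^*)$, where $\eps$ is a small constant. This gives $P_{j+1}$. Let $t'$ be its right endpoint if $t_j$ is the right endpoint of $P_j$, and its left endpoint otherwise. Let $t_{j+1}$ be the remaining endpoint.

We now redefine the map on $\Delta_j$. On the annulus $R/2\le|z-t_j|\le R$, add $(t'-t^*)(2-2|z-t_j|/R)$ to the similarity. The dilatation is $1+O(\eps)$, which is at most $K$ for small $\eps$. On the inner disc use the radial map
$$t_j+\varrho e^{i\alpha}\mapsto t'+H(\varrho)e^{i\alpha},$$
where $\log H$ is a piecewise linear function of $\log\varrho$ and
$$H(R/2)=R^*/2,\qquad H(r_j)=r_{j+1},\qquad H(r_je^{-T_j})=r_{j+1}e^{-T_{j+1}}.$$
Its slopes are as follows.
\begin{itemize}
\item The slope is $1$ below $r_je^{-T_j}$, and also where $|P_{j+1}|/2\le H\le2|P_{j+1}|$.
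\item On the rest of $[r_j,R/2]$ it is the constant $(s_{j+1}+T_{j+1}+O(1))/(e_j+O(1))$, which is close to $K'$.
\item On $[r_je^{-T_j},r_j]$ it is $(s_{j+1}/s_j)^{3/4}$.
\end{itemize}
We have $1/K'\le K'/p_a'\le s_{j+1}/s_j\le K'+o(1)$. So for large $s_1$ all slopes lie in $[1/K,K]$, and the new map is $K$-quasiconformal. Its inverse is a similarity on $\Delta_{j+1}=B(t_{j+1},|P_{j+1}|/4)$, as the next stage requires.

The parameters grow geometrically, since $s_{j+2}\ge K'^2s_j/(p_1'p_2')$. In each cylinder, the logarithm of the radius of the current disc drops by at most $Cs_{j+1}$ at this step.Hence $\log(1/R^*)\le C\sum_{i\le j}s_i\le Cs_{j+1}$, and Lemma \ref{deep} does apply at every stage. The discs are nested and shrink to a point in both cylinders. So the maps converge uniformly to a $K$-quasiconformal map. Let $\psi$ be its restriction to the real axis.

\medskip\noindent\emph{The contradiction.} Identify the two circles by $\psi$. Let $t_\infty$ be the common point of the discs, and let $\pi_j$ be the measure on the window of $P_j$ at $t_j$. The radial map takes $\pi_j$ to the measure on the window of $P_{j+1}$ at $t'$. This window avoids $\Delta_{j+1}$, so later stages do not affect it. Thus $d\Pi_{j+1}=\pm(\pi_{j+1}-\pi_j)$, where $\Pi_{j+1}$ is the function associated with $P_{j+1}$.

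We use the invariant pairing $\int u\,d\Pi$ on $H^{1/2}(\T)$, as in \cite{NS}. By Fourier series, $|\int u\,d\Pi|\le C\cE(u)^{1/2}\cE(\Pi)^{1/2}$ for continuous $u$. Apply this in the Euclidean coordinate of the surface that contains $P_{j+1}$. Since $\pi_j$ converges to the point mass at $t_\infty$, we obtain
\begin{equation}\label{contra}
\Bigl|u(t_\infty)-\int u\,d\pi_1\Bigr|\le C\bigl(\cE_1(u)+\cE_2(u)\bigr)^{1/2}\sum_js_j^{-1/6},
\end{equation}
and the sum is finite.

Suppose that a welding exists, normalized so that $t_\infty$ goes to $0$. Let $u_n$ be the restriction to the seam of $n\wedge\log_+\log_+(1/|z|)$. These planar functions have uniformly bounded Dirichlet integrals. By conformal invariance and Dirichlet's principle, $\cE_1(u_n)+\cE_2(u_n)$ is bounded. So is $\int u_n\,d\pi_1$, because $t_\infty$ is not in the support of $\pi_1$. But $u_n(t_\infty)=n$, which contradicts \eqref{contra}. \qed

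\section{Three questions}\label{s.q}

\begin{enumerate}
\item What happens at $K=K_c$? Both of our arguments need a strict inequality.
\item Does the formula for $K_c$ persist for critical chaos? For $\gamma_1=\gamma_2=2$ it gives $K_c=1$, so length-preserving gluings of dependent critical surfaces would lie exactly at the threshold.
\item The map in Theorem \ref{above} depends on the fields. For a fixed quasisymmetric $\psi$ and independent fields, does a welding almost surely exist, however large $K$ is?
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{AHS} M. Ang, N. Holden and X. Sun. The SLE loop via conformal welding of quantum disks. \emph{Electron. J. Probab.} 28, 2023.
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton, 2009.
\bibitem{AJKS} K. Astala, P. Jones, A. Kupiainen and E. Saksman. Random conformal weldings. \emph{Acta Math.} 207, 2011.
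\bibitem{BM} E. Bacry and J.-F. Muzy. Log-infinitely divisible multifractal processes. \emph{Comm. Math. Phys.} 236, 2003.
\bibitem{BJ} G. Baverez and A. Jego. Conformal welding and the matter--Liouville--ghost factorisation. arXiv:2502.17076.
\bibitem{BK} I. Binder and T. Kojar. Inverse of the Gaussian multiplicative chaos: Lehto welding of independent quantum disks. arXiv:2311.18163.
\bibitem{DMS} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.
\bibitem{DS} B. Duplantier and S. Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.
\bibitem{FS} S. Fan and J. Sung. Quasi-invariance for SLE welding measures. arXiv:2502.15669.
\bibitem{HP} N. Holden and E. Powell. Conformal welding for critical Liouville quantum gravity. arXiv:1812.11808.
\bibitem{JS} P. Jones and S. Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.} 38, 2000.
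\bibitem{Kah} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.
\bibitem{KMSc} K. Kavvadias, J. Miller and L. Schoug. Conformal removability of SLE$_4$. arXiv:2209.10532.
\bibitem{KMS} A. Kupiainen, M. McAuley and E. Saksman. Conformal welding of independent Gaussian multiplicative chaos measures. arXiv:2305.18062.
\bibitem{Lev} G. Levitt. On the cost of generating an equivalence relation. \emph{Ergodic Theory Dynam. Systems} 15, 1995.
\bibitem{NS} S. Nag and D. Sullivan. Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle. \emph{Osaka J. Math.} 32, 1995.
\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg. The $Tb$-theorem on non-homogeneous spaces. \emph{Acta Math.} 190, 2003.
\bibitem{Oik} K. Oikawa. Welding of polygons and the type of Riemann surfaces. \emph{K\=odai Math. Sem. Rep.} 13, 1961.
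\bibitem{Sha} A. Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.
\bibitem{She} S. Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44, 2016.
\bibitem{Vuo} M. Vuorinen. \emph{Conformal Geometry and Quasiregular Mappings}. Lecture Notes in Math. 1319, Springer, 1988.
\bibitem{Won} M. D. Wong. Universal tail profile of Gaussian multiplicative chaos. \emph{Probab. Theory Related Fields} 177, 2020.
\end{thebibliography}

\end{document}
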